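\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1:}}

\begin{document}
\title[Monge-Amp\`ere equation with exponential right hand side]{Monge-Amp\`ere equation with exponential right hand side and toric Calabi-Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider convex solutions of $\det(D^2u)=e^{x_1}$ on $\R^n$, $n\ge2$. The gradient image of every solution is the region above the graph of a convex function. When this region is a polyhedron, or more generally is at bounded distance from a cone, we classify all solutions, with no assumption on their behavior at infinity. They are parametrized by positive semidefinite $(n-1)\times(n-1)$ matrices. As a consequence we find all complete torus invariant Ricci-flat K\"ahler metrics on toric Calabi-Yau manifolds of finite type, and in particular on $\mathbb C^n$, in every dimension.
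\end{abstract}

\maketitle

\section{Introduction}

By the theorem of J\"orgens \cite{jor}, Calabi \cite{cal} and Pogorelov \cite{pog}, the convex solutions of $\det(D^2u)=1$ on $\R^n$ are paraboloids. Much work has gone into deciding what remains of this theorem for $\det(D^2u)=f$. Caffarelli-Li \cite{cl1} treated the case that $f=1$ outside a compact set. Bao-Li-Zhang \cite{blz} allowed $f=1+O(|x|^{-\beta})$ with $\beta>2$. They found the asymptotic behavior of every solution and, for $n\ge3$, constructed a unique solution with each prescribed behavior. Periodic data are treated in \cite{cl2,jltt} and perturbations of finite mass in \cite{jtx}. In all these works $f$ looks like a constant from far away, and the solutions look like paraboloids. For the equation of translating solitons in the plane, where the data grow like a power, see Choi-Choi-Kim \cite{cck}.

In this article we carry out the same program for
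\begin{equation}\label{eq}
\det(D^2u)=e^t,\qquad x=(t,y)\in\R\times\R^k,\quad k=n-1\ge1.
\end{equation}
Every equation $\det(D^2u)=e^{a\cdot x+b}$ with $a\ne0$ can be put in this form. It is the equation for a torus invariant Ricci-flat K\"ahler metric. The right hand side is not doubling, and the solutions are not close to paraboloids.

A convex Alexandrov solution of (\ref{eq}) on $\R^n$ is called an entire solution. We write $Du=(q,p)\in\R\times\R^k$, and $A[p]=p^TAp$ for a symmetric matrix $A$. The first theorem holds for all entire solutions.

\begin{thm}\label{thm1}
Let $u$ be an entire solution of (\ref{eq}). Then there is a convex function $g:\R^k\to\R$ such that $Du$ is a diffeomorphism of $\R^n$ onto
$$P_g:=\{(q,p):\ q>g(p)\}.$$
\end{thm}

So the problem is to find the solutions with a given $g$. Let $h_\Delta(p)=\max_{\sigma\in\Delta}\sigma\cdot p$. We assume
$$(GA):\qquad g \mbox{ is convex, and } \sup_{\R^k}|g-h_\Delta|<\infty \mbox{ for a compact convex set }\Delta\subset\R^k.$$
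This holds whenever $P_g$ is a polyhedron. Let $b(e)=h_\Delta(e)+h_\Delta(-e)$ be the width of $\Delta$, and let
$$\mathcal A_\Delta:=\{A:\ A \mbox{ is a symmetric } k\times k \mbox{ matrix},\ A\ge0,\ b(e)>0 \mbox{ for all } e\in\ker A\setminus\{0\}\}.$$
If $\Delta$ has interior points, $\mathcal A_\Delta$ consists of all positive semidefinite matrices. The asymptotic behavior of $u$ is read from its partial Legendre transform
$$v(t,p)=\sup_{y}\,(p\cdot y-u(t,y)).$$
Our main theorem is

\begin{thm}\label{thm2}
Let $g$ satisfy (GA).

(i) For every entire solution $u$ of (\ref{eq}) with $Du(\R^n)=P_g$, the limit
\begin{equation}\label{defA}
A=\lim_{t\to\infty}D_p^2v(t,p)
\end{equation}
exists, does not depend on $p$, and belongs to $\mathcal A_\Delta$.

(ii) For every $A\in\mathcal A_\Delta$ there is an entire solution with $Du(\R^n)=P_g$ that satisfies (\ref{defA}). It is unique up to a translation in $y$ and an additive constant.
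\end{thm}

The proof also gives the leading term at infinity, with a rate; see (\ref{asym}). It is the sum of a paraboloid in $\operatorname{rank}A$ variables and a self-similar solution in the other variables.

Next we turn to the geometric meaning. Let $g=\max_i(\sigma_i\cdot p+c_i)$ with finitely many $\sigma_i\in\mathbb Z^k$. Suppose that $\overline{P_g}$ is a Delzant polyhedron: it has a vertex, and the normals $(1,-\sigma_i)$ of the facets through each vertex form a basis of $\mathbb Z^n$. The associated toric manifold $X\supset(\mathbb C^*)^n$ has trivial canonical bundle, and we call it a toric Calabi-Yau manifold of finite type. The constants $c_i$ record the K\"ahler class. We regard functions of $x$ as functions on $(\mathbb C^*)^n$, with $x_j=\log|w_j|^2$.

\begin{thm}\label{thm3}
For such $g$ and every $A\ge0$, the form $i\partial\bar\partial u$ given by Theorem \ref{thm2} extends to a smooth complete Ricci-flat K\"ahler metric on $X$. Conversely, up to the action of $(\mathbb C^*)^n$, every complete torus invariant Ricci-flat K\"ahler metric on $X$ arises in this way for some constants $c_i$.
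\end{thm}

For $X=\mathbb C^n$ the constants $c_i$ can be removed by adding a linear function to $u$, so we obtain

\begin{cor}\label{cor1}
Modulo diagonal linear maps, the complete $T^n$-invariant Ricci-flat K\"ahler metrics on $\mathbb C^n$ correspond bijectively to the positive semidefinite $(n-1)\times(n-1)$ matrices. The flat metric corresponds to $A=0$.
\end{cor}

For $n=2$ the equation for $v$ is linear, and the solutions are
$$v_{pp}(t,p)=A+\int_{\R}\frac{dg'(\tau)}{\sqrt{4e^t+(p-\tau)^2}}.$$
These are the ALE and multi-Taub-NUT metrics of Gibbons-Hawking \cite{gh}; see \cite{sd} for uniqueness. For $n\ge3$ the equation for $v$ is a nonlinear version of their ansatz (Pedersen-Poon \cite{pp}), and several families of solutions are known. Cones were constructed by Futaki-Ono-Wang \cite{fow} and Berman \cite{ber}. Asymptotically conical metrics were constructed by van Coevering \cite{vc}, and Conlon-Hein \cite{ch} proved uniqueness when a rate of convergence to the cone is assumed. Y. Li \cite{li} constructed Taub-NUT type metrics on $\mathbb C^3$ depending on a positive definite $2\times2$ matrix, and Ma \cite{ma} extended the construction to $\mathbb C^n$. Apostolov-Cifarelli \cite{ac} found explicit metrics on $\mathbb C^n$ with volume growth $2n-1$. To our knowledge, neither existence for general $X$ and $A$ nor a classification without asymptotic assumptions was known for any $n\ge3$.

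We do not treat polyhedra with infinitely many facets that violate (GA). In dimension two these give the metrics of \cite{akl}, and the formula above suggests the following.

\medskip

\emph{Conjecture: For a convex $g$, there is an entire solution with gradient image $P_g$ and $A>0$ if and only if $\int_{\R^k}|g|(1+|p|)^{-n-1}dp<\infty$.}

\medskip

The paper is arranged as follows. In section two we show that the normalized entire solutions form a compact set, and prove Theorem \ref{thm1}. In section three we identify a blow-down of an arbitrary solution. Section four contains a stability estimate near these blow-downs. It yields asymptotics, uniqueness and existence in section five. Theorem \ref{thm3} is proved in section six, and the appendix states the known results (A1)--(A5) that we quote.

Several ideas come from earlier work. Tangential estimates for both $u$ and its Legendre transform were used by Jhaveri-Savin \cite{js} to prove a Liouville theorem in a half space. The functional in section three is the toric Ding functional of \cite{bb}, and its monotonicity under scaling plays the role of the formula of Collins-Tong \cite{ct}. Lemma \ref{linear} is a toric counterpart of the description of harmonic functions on Calabi-Yau cones by Hein-Sun \cite{hs}. The combination of a nonconcentration estimate with an iteration modulo symmetries follows the strategy of Sz\'ekelyhidi \cite{sz}.

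\section{A compactness proposition}

In this section constants depend only on $n$ unless stated otherwise. We write $a\approx b$ for $cb\le a\le Cb$.

Let $u$ be an entire solution and $u^*$ its Legendre transform. By (A2), $u$ is smooth and strictly convex, so $Du$ is a diffeomorphism onto an open convex set $P$. Let $\Pi$ be the projection of $P$ to the $p$ variables. For $p\in\Pi$ the supremum defining $v$ is attained, and $(t,p)\in\R\times\Pi$ are global coordinates. We have
\begin{equation}\label{veq}
v_t=-q,\quad v_p=y,\quad v_{pp}=u_{yy}^{-1},\quad u^*=v-tv_t,\quad \lambda:=-v_{tt}=e^t\det v_{pp}.
\end{equation}
We call $v$ an entire solution too. We use the metric $D^2u$ and the operator
$$L=u^{ij}\partial_{ij}=\lambda^{-1}\partial_{tt}+v^{ab}\partial_{p_ap_b},$$
which satisfies $Lt=Lp_a=0$, $Lq=1$, $Lu=n$ and $Lu^*=n+t$. In the variables $z=(q,p)$, $L$ is the linearization of the concave equation
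\begin{equation}\label{dual}
\log\det D^2u^*+u^*_q=0.
\end{equation}

If $\ell,\ell'$ are affine and $(\det B)^2=\mu^{k-1}e^T$, then
\begin{equation}\label{sym}
\mu^{-1}v(t+T,p_1+Bp)+\ell(p)+t\ell'(p)
\end{equation}
is again an entire solution. We say that $v$ is normalized if $v(0,p)=\frac12|p|^2+O(|p|^3)$ and $v_t(0,p)=O(|p|^2)$. Any solution can be normalized at any point $(T,p_1)$, by taking $\mu=\lambda(T,p_1)$ and $B^Tv_{pp}(T,p_1)B=\mu I$.

Set $g(p)=\lim_{t\to-\infty}q(t,p)$ and $\delta=q-g>0$. We call $g$ the flux of $v$. It is convex because $P$ is convex.

\begin{lem}\label{decay}
The flux is finite on $\Pi$, and $\delta(t,p)\le Ce^{-c(T-t)}\delta(T,p)$ for $t\le T$.
\end{lem}

\pf{Lemma \ref{decay}} We may take $p=0$. Let $\varphi(t)=\min_yu(t,y)=-v(t,0)$, so that $\varphi'=q(\cdot,0)$. Let $\ell_T(t)$ be the chord of $\varphi$ over $[a,a+T]$. The set $S_T=\{u<\ell_T(t)\}$ is bounded and convex, and it projects onto $(a,a+T)$. Let $d_T=\max(\ell_T-\varphi)$.

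For $T\ge2$ we have $S_2\subset S_T$. On the dilate $\frac12S_T$ about the centroid, $t\ge a+T/(2n+2)$. So (A1) gives
$$d_2^n\le Ce^a|S_2|^2\le Ce^a|S_T|^2\le Ce^{-cT}d_T^n.$$
On the other hand
$$d_2\ge\frac12\int_a^{a+1}(s-a)\varphi''\,ds,\qquad d_T\le\int_a^{a+T}(s-a)\varphi''\,ds.$$
For large $T$ the part of the last integral over $[a,a+1]$ can be absorbed. With $\tau=a+1$ we obtain
$$\varphi'(\tau)-\varphi'(\tau-\tfrac12)\le CTe^{-cT}\big(\varphi'(\tau+T)-\varphi'(\tau)\big).$$
Fix an integer $T=T_0$ with $2CT^2e^{-cT}\le\frac14$, and sum over $\tau,\tau-\frac12,\dots$. For every integer $j\ge1$ this gives
$$\varphi'(\tau)-\varphi'(\tau-\tfrac j2)\le\tfrac14\big(\varphi'(\tau+T_0)-\varphi'(\tau-\tfrac j2)\big).$$
Hence $\varphi'(-\infty)$ is finite and $\delta(\tau,0)\le\frac14\delta(\tau+T_0,0)$. $\Box$

\medskip

Since $v+(T-t)v_t-v(T,p)=\int_t^T(q(s,p)-q(t,p))\,ds$, it follows that
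\begin{equation}\label{ustar}
v(T,p)\le u^*-Tq=v+(T-t)v_t\le v(T,p)+C\delta(T,p),\qquad t\le T.
\end{equation}
The first inequality holds for all $t$.

\begin{lem}\label{local}
If $v$ is normalized, then $\delta(0,0)\approx1$. Moreover $v$ is defined on a ball of radius $c$ about the origin, where $v_{pp}\approx I$, $\lambda\approx1$ and $|D^jv|\le C_j$. In particular $\lambda\approx\delta$ everywhere, for every entire solution.
\end{lem}

\pf{Lemma \ref{local}} Here $u(0)=0$, $Du(0)=0$ and $D^2u(0)=I$. Let $\delta_0=\delta(0,0)$ and $S=\{u<\delta_0\}$. We have $\varphi'>-\delta_0$ everywhere, $\varphi'\le-\frac34\delta_0$ for $t\le-T_0$, and $\varphi'\ge3\delta_0$ for $t\ge T_0$. So the projection of $S$ to the $t$ axis contains $(-1,0]$ and lies in $\{|t|\le T_0+2\}$.

Choose a linear map $G$ such that $G^{-1}S$ lies between concentric balls of radii $1$ and $n$. Then $\tilde u=\delta_0^{-1}u\circ G$ solves $\det D^2\tilde u=\kappa e^{t\circ G}$, where $\kappa$ is a constant and $|D(t\circ G)|\approx1$. By (A1), $\kappa\approx1$, and the origin has distance at least $c$ from the boundary. By (A2), $D^2\tilde u\approx I$ near the origin, and all derivatives of $\tilde u$ are bounded there. Thus $G^TG\approx\delta_0I$. Since $|D(t\circ G)|\approx1$, this forces $\delta_0\approx1$. The bounds for $v$ follow from those for $u$. $\Box$

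\medskip

We need the following form of Pogorelov's computation. For a vector $\xi$ with $t$-component $\xi_0$, the function $M=u_{\xi\xi}=|\nabla u_\xi|^2$ satisfies
\begin{equation}\label{kato}
L\log M\ge\frac1{2k}|\nabla\log M|^2-\frac{\xi_0^2}{kM}.
\end{equation}
Indeed, take linear coordinates in which $D^2u=I$ at the given point and $\xi$ is along the first axis. Differentiating the equation gives
$$L\log M=\sum_{i\ge2}u_{11i}^2+\sum_{i,j\ge2}u_{1ij}^2,\qquad \sum_{i\ge2}u_{1ii}=\xi_0M^{-1/2}-u_{111}.$$
Now (\ref{kato}) follows from the Cauchy-Schwarz inequality.

\begin{lem}\label{pog}
$v_{pp}(T,p)\le Cv_{pp}(t,p)$ for $t\le T$.
\end{lem}

\pf{Lemma \ref{pog}} Normalize at $(T,p)$, and then add a term $t\ell'(p)$ so that $g\ge g(0)=0$. For a unit vector $e$ in the $y$ variables we have to bound $M=u_{ee}$ on $\{p=0,\ t\le0\}$.

Let $\phi=x\cdot Du=u+u^*$, so that $L\phi=2n+t$. By (\ref{ustar}) and Lemma \ref{local}, $u^*\ge v(0,p)\ge\max(0,c|p|-C)$. By Lemma \ref{decay}, $u\ge\varphi(t)\ge c\max(t,0)-C$. Let $\eta=1+\epsilon t-\phi$ with $\epsilon>0$ small. Then $\{\eta\ge0\}$ is compact, and on this set $|p|\le C$, $\eta\le C$ and $L\eta\ge-C$.

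Consider the maximum point of $\log M+4k\log\eta+\kappa(p\cdot e)^2$. There
$$|\nabla\log M|^2\ge8k^2|\nabla\eta|^2/\eta^2-4\kappa^2(p\cdot e)^2M.$$
Since $L(p\cdot e)^2=2M$, inequality (\ref{kato}) gives $0\ge\kappa M-C/\eta$ at this point, if $\kappa$ is a small constant. Hence $\eta^{4k}M\le C$ on $\{\eta>0\}$. On $\{p=0,\ t\le0\}$ we have $\phi=tq\le0$. Letting $\epsilon\to0$ finishes the proof. $\Box$

\medskip

Set
$$E_T=\{p:\ v_{pp}(T,0)[p]\le\lambda(T,0)\},\qquad H_T=\lambda(T,0)\,v_{pp}(T,0).$$
Normalizing at $(T,0)$ turns $E_T$ into the unit ball. The three lemmas give
\begin{equation}\label{grow}
E_T\supset ce^{c(T-t)}E_t,\qquad ce^{c(T-t)}\le\frac{\lambda(T,0)}{\lambda(t,0)}\le Ce^{C(T-t)},\qquad t\le T.
\end{equation}

\begin{prop}\label{compact}
$\Pi=\R^k$. Every sequence of normalized entire solutions has a subsequence that converges in $C^\infty_{loc}(\R\times\R^k)$ to an entire solution, and the fluxes converge locally uniformly.
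\end{prop}

\pf{Proposition \ref{compact}} Since $cE_T\subset\Pi$, (\ref{grow}) gives $\Pi=\R^k$. We can join the origin to $(t,p)$ by going along the $t$ axis to a time $T$ with $p\in cE_T$, then to $(T,p)$, and then to $(t,p)$. Apply Lemma \ref{local} at a bounded number of points on this path. This gives locally uniform bounds for $\lambda^{\pm1}$, $v_{pp}^{\pm1}$ and all derivatives of $v$. So a subsequence converges to a smooth solution of the last equation in (\ref{veq}). The fluxes converge by Lemma \ref{decay}.

It remains to show that the limit is superlinear in $p$, so that its partial Legendre transform is finite on $\R^n$. After normalizing at $(t,0)$ it suffices to do this for $t=0$.

We claim that a normalized entire solution has $H_T\ge cT^{-2}I$ for $T\ge1$. The set $\{y:u(0,y)\le1\}$ contains a ball of radius $c$. Take convex combinations of this ball with the minimum point of $u(T+1,\cdot)$. We find a ball of radius $c/(T+1)$ on which
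$$u(T,\cdot)\le1+\varphi(T+1)\le\varphi(T)+C\lambda(T,0).$$
By Lemma \ref{local} at $(T,0)$, this sublevel set lies in a translate of $CH_T^{1/2}B_1$. The claim follows.

Let $e$ be a unit vector and $R_Te\in\partial E_T$. For $0\le r\le cR_T$, Lemmas \ref{pog} and \ref{local} give
$$v_{ee}(0,re)\ge c\,v_{ee}(T,0)=c\,H_T[e]^{1/2}/R_T\ge c/(TR_T).$$
This passes to the limit. By (\ref{grow}), $R_T$ at least doubles when $T$ increases by a fixed amount. Hence $\int_0^\infty v_{ee}(0,re)\,dr\ge c\sum_j1/j=\infty$. $\Box$

\medskip

Since $q(\cdot,p)$ increases from $g(p)$ to $+\infty$, this also proves Theorem \ref{thm1}.

A set of entire solutions will be called a compact family if, after adding affine functions of $p$, it is precompact in the sense of Proposition \ref{compact}. After this addition, (\ref{ustar}) shows that $u^*$ is uniformly bounded on bounded subsets of $P$. The next lemma says that subsolutions do not concentrate at $t=-\infty$.

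\begin{lem}\label{maxp}
Let $v$ belong to a compact family and let $t_0\le0$. Suppose that $L\Phi\ge0$ and $\Phi\le1$ in $\{t\le t_0,\ |p|\le2\}$, and that $\Phi\le0$ for $t=t_0$. Then $\Phi\le Ce^{ct_0}$ in $\{t\le t_0,\ |p|\le1\}$, where $C$ depends on the family.
\end{lem}

\pf{Lemma \ref{maxp}} Fix $|p_1|\le1$. Let $t_1=t_0+n$, and let $\ell$ be the tangent plane of $v(t_1,\cdot)$ at $p_1$. The function $\beta=u^*-t_1q-\ell(p)$ satisfies $L\beta=t-t_0\le0$. By (\ref{ustar}) and Lemmas \ref{pog} and \ref{decay},
$$\beta\ge c|p-p_1|^2,\qquad \beta(t,p_1)\le Ce^{ct_0}.$$
The maximum principle gives $\Phi\le C\beta+\epsilon(t_0-t)$ for every $\epsilon>0$. $\Box$

\section{Blow-down at infinity}

We first consider directions in which $P$ is invariant.

\begin{lem}\label{flat}
If $g(p+re)=g(p)$ for all $p$ and $r$, then $v_{ee}\le u^*_{ee}\le C(n)\,v_{ee}(T,0)$ everywhere, for every $T$.
\end{lem}

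\pf{Lemma \ref{flat}} The first inequality holds because $v_{pp}$ is a Schur complement of $D^2u^*$. The function
$$\Phi(z)=u^*(z+re)+u^*(z-re)-2u^*(z)\ge0$$
is defined on all of $P$, and $L\Phi\ge0$ by the concavity of (\ref{dual}). Let $a(T)$ be its supremum over $\{t\le T,\ p\in E_T\}$. Fix $T_1>0$ such that $E_{T+T_1}\supset2E_T$ for all $T$.

Normalize at $(T,0)$. This divides $\Phi$ by $\lambda(T,0)$. The vector $re$ becomes a vector whose $p$-component has length $\rho=r(v_{ee}/\lambda)^{1/2}(T,0)$. Its $q$-component is $O(\rho)$, because it is tangent to the graph of the normalized flux. So if $\rho$ is small depending on $t_0\le0$, Proposition \ref{compact} gives $a(T)\le C\lambda(T,0)$ and
$$\Phi\le C(t_0)r^2v_{ee}(T,0)\quad\mbox{on }\{T+t_0\le t\le T,\ p\in2E_T\}.$$
By Lemma \ref{maxp},
$$a(T)\le C(t_0)r^2v_{ee}(T,0)+Ce^{ct_0}a(T+T_1).$$
Fix $t_0=t_0(n)$ so that the factor $Ce^{ct_0}$ beats the growth of $\lambda$ in (\ref{grow}). If $r$ is small, $\rho$ is small at all later times as well. Iterating and using Lemma \ref{pog}, we get $a(T)\le Cr^2v_{ee}(T,0)$.

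Letting $r\to0$ gives $u^*_{ee}\le Cv_{ee}(T,0)$ on $\{t\le T,\ p\in E_T\}$. These sets exhaust $\R\times\R^k$ as $T\to\infty$, and another use of Lemma \ref{pog} completes the proof. $\Box$

\medskip

For the rest of this section $v$ is an entire solution whose flux satisfies (GA), and constants may depend on $v$.

\begin{lem}\label{K}
There is a subspace $K\subset\R^k$ such that $b>0$ on $K\setminus\{0\}$, and $H_T[e]\approx|e|^2$ for $e\in K$ and $T\ge0$. If $K'$ is any complement of $K$, then $H_T\to\infty$ uniformly on the unit sphere of $K'$, and for large $T$
\begin{equation}\label{split}
H_T[p'+p'']\approx H_T[p']+|p''|^2,\qquad p'\in K',\ p''\in K.
\end{equation}
\end{lem}

\pf{Lemma \ref{K}} Normalize at $(T,0)$. The direction $e$ becomes a unit vector $\hat e$, and the slopes of the new flux in the direction $\hat e$ lie in an interval of length $b(e)H_T[e]^{-1/2}$. By (GA), the second difference of the new flux at $0$ with step $\hat e$ equals this length up to $O(1/\lambda(T,0))$. So Proposition \ref{compact} gives
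\begin{equation}\label{lower}
b(e)^2\le CH_T[e],\qquad T\ge0.
\end{equation}

If $b(e)=0$, a term $t\ell'(p)$ makes $g$ invariant in the direction $e$. Then Lemma \ref{flat} and (\ref{grow}) give $H_{T+T_2}[e]\ge3H_T[e]$ for some $T_2(n)>0$. By Proposition \ref{compact} there is therefore $\epsilon(n)>0$ such that
$$b(e)^2\le\epsilon H_T[e]\quad\Longrightarrow\quad H_{T+T_2}[e]\ge2H_T[e].$$
Once the left side holds for some $e\ne0$, it holds at all the times $T+jT_2$, and $H_T[e]\to\infty$.

Let $K=\{e:\sup_{T\ge0}H_T[e]<\infty\}$. This is a subspace, and $\epsilon H_T[e]<b(e)^2$ on $K\setminus\{0\}$. Every $e\notin K$ satisfies the open condition $b(e)^2<\epsilon H_T[e]$ at some time. By compactness of the unit sphere, $H_T\to\infty$ uniformly on $K'$. Finally, $H_T[p'+p'']^{1/2}$ is at least $c|p''|-C|p'|$ by (\ref{lower}), and at least $H_T[p']^{1/2}-C|p''|$ by the triangle inequality. This gives (\ref{split}). $\Box$

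\medskip

Next we describe the models. Let $K$ be a subspace with $b>0$ on $K\setminus\{0\}$, and set $l=\dim K$ and $m=l+1$. Using (\ref{sym}) we choose coordinates $p=(p',p'')\in\R^{k-l}\times\R^l$ with $K=\{p'=0\}$. The projection $\Delta''$ of $\Delta$ to $\R^l$ has interior points. Adding $t$ times a linear function to $v$ translates $\Delta$. In this way we put the origin at the Santal\'o point of $\Delta''$. That is, $0$ is an interior point of $\Delta''$, and the polar body $(\Delta'')^\circ$ has barycenter $0$.

A function $u_C(t,y'')=e^{t/m+\phi(y'')}$ is an entire solution in dimension $m$ with flux $h_{\Delta''}$ exactly when $\phi$ is convex,
$$\det D^2\phi=m^2e^{-m\phi},\qquad mD\phi(\R^l)=\operatorname{int}(\Delta'')^\circ.$$
By (A4) such a $\phi$ exists and is unique up to translation. For $l=0$ we take $u_C=e^t$. Let
$$u_V=\tfrac12|y'|^2+u_C(t,y''),$$
and let $V$ be its partial Legendre transform. The flux of $V$ is $g_V=h_{\Delta''}(p'')$.

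For $s\in\R$ and $G\in GL(k-l)$ define
$$v_{s,G}(t,p)=e^{-s}v\big(t+ms+\log(\det G)^2,\ e^{s/2}Gp',\ e^sp''\big),\qquad v_s=v_{s,I}.$$
This is a group action by symmetries of the form (\ref{sym}). We have $V_{s,G}=V$ when $G$ is orthogonal. By (GA), the flux of $v_{s,G}$ satisfies
\begin{equation}\label{flux}
|g_{s,G}(p)-g_V(p)|\le C\big(e^{-s/2}|G||p'|+e^{-s}\big).
\end{equation}
Finally let $Z=\{t\le0,\ |p|\le1\}$ and
$$\|w\|=\sup_Z\frac{|w|}{1+|t|},\qquad [w]=\min\{\|w-\ell(p)\|:\ \ell\mbox{ affine}\}.$$
By Lemma \ref{decay}, convergence in a compact family implies convergence in $[\,\cdot\,]$.

\begin{prop}\label{blow}
Let $K$ be as in Lemma \ref{K}. There are $s_i\to\infty$ and $G_i$ such that $e^{-s_i/2}|G_i|\to0$ and $[v_{s_i,G_i}-V]\to0$.
\end{prop}

\pf{Proposition \ref{blow}} Call a limit of $v_{s_i,G_i}+\ell_i(p)$, with $s_i\to\infty$ and $e^{-s_i/2}|G_i|\to0$, a blow-down of $v$. By a diagonal argument, a blow-down of a blow-down is a blow-down. We reach $V$ in three steps.

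\medskip

\noindent{\bf Step one.} For large $T$ let $e^s=\lambda(T,0)$ and $G=v_{p'p'}(T,0)^{-1/2}$. By Lemma \ref{K}, $e^{-s/2}|G|\to0$. By (\ref{split}), $v_{s,G}$ differs from the normalization of $v$ at $(T,0)$ by a symmetry (\ref{sym}) with bounded $B^{\pm1}$ and $T$. The term $\ell'$ is also bounded, by (\ref{flux}). So the $v_{s,G}$ form a compact family. Let $v^1$ be a limit. Its flux is $g_V$, and its matrices $H_T$ are bounded on $K$.

\medskip

\noindent{\bf Step two.} By Lemmas \ref{flat} and \ref{pog}, $v^1_{p'p'}(T,0)\approx I$ for $T\ge0$. So the $v^1_s$ with $s\ge0$ form a compact family. Let $v^2$ be a limit as $s\to\infty$.

Fix a vector $e$ in the $p'$ variables, and let $N=u^*_{ee}$ for the solution $v^1$. By Lemma \ref{flat}, $\bar N=\sup N<\infty$. Differentiating (\ref{dual}) twice gives $LN=|D^2u_e^*|^2\ge0$, where the norm is that of the metric. The rescaling $v^1\mapsto v^1_s$ changes $N$ only by a change of variables.

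We claim that $u^*_{ee}\equiv\bar N$ for $v^2$. If not, $u^*_{ee}<\bar N$ everywhere by the strong maximum principle. Choose $t_0$ so that $Ce^{ct_0}\le\frac12$ in Lemma \ref{maxp}. Along the sequence, $N\le\bar N-\kappa$ on $\{t=t_0,\ |p|\le2\}$ for some $\kappa>0$. Hence $N\le\bar N-\kappa/2$ on $\{t\le t_0,\ |p|\le1\}$. In the original variables these sets exhaust $\R\times\R^k$, which contradicts the definition of $\bar N$.

So for $v^2$ we have $D^2u_e^*=0$. Since $Lu_e^*=0$, the affine function $u_e^*$ does not depend on $q$. Therefore, up to an affine function of $p$,
$$v^2=\tfrac12A'[p'+Sp'']+v''(t,p''),$$
with $A'>0$ and $v''$ convex in $p''$. Since $H_T$ is bounded on $K$ and $\lambda\to\infty$, we have $S=0$. After applying some $G$ we may assume $A'=I$. Then $v''$ is an entire solution in dimension $m$ with flux $h_{\Delta''}$, and the $v''_s$ with $s\ge0$ form a compact family. If $l=0$ this finishes the proof.

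\medskip

\noindent{\bf Step three.} Let $u(t,y)$ now denote the solution corresponding to $v''$. Its gradient image $P$ is a cone, and $v''_s$ corresponds to $u_s=e^{-s}u(t+ms,y)$. Let $\nu$ be the probability measure on $P$ proportional to $e^{-mq}dz$. By our choice of origin its barycenter is $(1,0)$. So the functional
$$\mathcal D(u)=\int_Pu^*\,d\nu-\log\int_{\R^m}e^{t-u}\,dx$$
is unchanged by translations in $y$ and by additive constants.

Modulo affine functions of $p$, the functions $u_s^*$ are uniformly bounded on $P\cap\{q\le3\}$. Using this at the scales $s,s+1,\dots$ gives $|u_s^*-\ell_s(p)|\le C(1+q)^2$. Since $u_s\le u_s^*(2z)-2u_s^*(z)$, the function $u_s$ also has polynomial growth in $z$. Thus $\mathcal D(u_s)$ is bounded above for $s\ge0$, and we may differentiate under the integral signs.

Put $h=mq-u_s$. Then $\partial_su_s=h$ and $\partial_su_s^*=-h$. The map $Du_s$ pushes the probability measure proportional to $e^{t-u_s}dx$ forward to $\rho_s\nu$, where $\rho_s$ is a constant multiple of $e^h$. Hence
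$$\frac d{ds}\mathcal D(u_s)=\int h\,(\rho_s-1)\,d\nu=\int(\rho_s-1)\log\rho_s\,d\nu\ge0.$$
So $\rho_s\to1$ in measure along a sequence $s\to\infty$, and $h$ is constant for a limit solution. After adding a constant, this limit satisfies $u=mu_t$. It therefore has the form $e^{t/m+\phi(y)}$, and it equals $u_C$ up to a translation in $y$. $\Box$

\section{A stability proposition}

In this section constants depend only on $V$. Let
$$\Theta_s(t,p)=(t+ms,e^{s/2}p',e^sp''),\qquad w_s=e^{-s}w\circ\Theta_s.$$
A solution on $\Theta_sZ$ means a smooth function on this set with $v_{pp}>0$ and $-v_{tt}=e^t\det v_{pp}$, whose flux is continuous. If solutions on $Z$ converge to $V$ locally uniformly, they converge smoothly in the interior of $Z$. This follows from (A2) applied to their partial Legendre transforms. In particular, by Proposition \ref{compact}, there is $\epsilon_*>0$ such that
$$\mathcal U=\{\tilde v \mbox{ entire}:\ [\tilde v-V]\le\epsilon_*\}$$
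is a compact family.

The following proposition is used for all three assertions of Theorem \ref{thm2}.

\begin{prop}\label{stab}
There are $\epsilon_1,C>0$ with the following property. Let $s_0\le N$. Let $\tilde v$ be an entire solution with flux $\tilde g$, and let $v$ be a solution on $\Theta_NZ$ with flux $g$. Suppose that $\tilde g$ is Lipschitz in $p'$ with constant $\epsilon_1e^{s_0/2}$, and that
$$[\tilde v_s-V]\le\epsilon_1,\qquad \sup_{|p|\le1}|g_s-\tilde g_s|\le\Omega e^{-s/2}\qquad\mbox{for }s_0\le s\le N.$$
If $E:=[v_N-\tilde v_N]+\Omega e^{-s_0/2}\le\epsilon_1$, then $[v_{s_0}-\tilde v_{s_0}]\le CE$.
\end{prop}

We begin with the operator $L$ of the model $V$. Let $\mathcal J$ be the space of functions
$$\ell(p)+B[p']-2(\operatorname{tr}B)\,q,\qquad \ell\mbox{ affine},\ B\mbox{ symmetric},$$
where $q=-V_t$. They solve $Lw=0$. For $\nu\in\mathcal J$ and $s\ge0$ we have $\nu_s\in\mathcal J$ and $\sup_Z|\nu_s|\le C\sup_Z|\nu|$.

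\begin{lem}\label{linear}
For every $\eta>0$ there is $J>0$ such that, if $Lw=0$ and $|w|\le1$ in $Z$, then $|(w-\nu)_{-J}|\le\eta$ in $Z$ for some $\nu\in\mathcal J$.
\end{lem}

\pf{Lemma \ref{linear}} We first prove a Liouville theorem: if $Lw=0$ in $\R\times\R^k$ and $\sup_Z|w_s|\le C(1+s)$ for $s\ge0$, then $w\in\mathcal J$.

We work in the variables $x$, with $u=u_V$. The flow $\Theta_s$ is generated by $Y=m\partial_t+\frac12y'\cdot\partial_{y'}$. Since $u_C^{ij}(u_C)_j\partial_i=m\partial_t$, the operator $\mathcal L=L-Y$ is symmetric with respect to the finite measure
$$\gamma=e^{-|y'|^2/4}\,e^{t-u_C}\,dx.$$
Let $e^{\tau\mathcal L}$ be its minimal semigroup. The function $w\circ\Theta_{s-\tau}$ solves $\partial_\tau W=\mathcal LW$. Since $Z\supset\{u\le c\}$, we have $|w_s|\le C(1+s)(1+u)^2$.

The function $\Lambda=(1+u)^3-t+C$ is positive and proper. It satisfies $\mathcal L\Lambda\le C\Lambda$, because $\mathcal Lu=n-u$ and $|\nabla u|^2\le2u$. Moreover $(1+u)^2=o(\Lambda)$ at infinity. So the maximum principle on an exhaustion of $\R^n$ gives $e^{\tau\mathcal L}1=1$ and
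$$w=e^{s\mathcal L}(w\circ\Theta_s),\qquad \|w\circ\Theta_s\|_{L^2(\gamma)}\le C(1+s)e^s.$$
Letting $s\to\infty$, we see that $w$ lies in the spectral subspace of $-\mathcal L$ for the interval $[0,1]$.

Now $-\mathcal L$ is the sum of two operators in separate variables. In $y'=p'$ it is an Ornstein-Uhlenbeck operator, whose eigenvalue on the Hermite polynomials of degree $j$ is $j/2$. In $(t,y'')$, by (A5) applied to $u_C-t$, its spectrum lies in $\{0\}\cup[1,\infty)$, and the eigenfunctions for $0$ and $1$ are affine in $(q,p'')$. Hence $w$ is a quadratic polynomial in $p'$ plus an affine function of $(q,p'')$. Since $Lw=0$, we get $w\in\mathcal J$.

For $w$ as in the lemma and integers $i\le0$, let $d(i)=\min_{\nu\in\mathcal J}\sup_Z|(w-\nu)_i|$. We claim that there is $j$, independent of $w$, such that
$$d(i)\le\tfrac12\max_{i\le i'\le i+j}d(i')\qquad\mbox{whenever }i\le-j.$$
The lemma follows from this claim by iteration.

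If the claim fails, we rescale and subtract an element of $\mathcal J$. We obtain solutions $w^j$ on $\Theta_jZ$ with $\sup_Z|w^j|=d(0)=1$, and $d(i)\le2$ for $0\le i\le j$. Comparing the minimizers at consecutive scales gives $\sup_Z|w^j_i|\le C(1+i)$. A subsequence converges locally uniformly, and its limit $w$ lies in $\mathcal J$ by the Liouville theorem. Lemma \ref{maxp}, applied to multiples of $\pm(w^j-w)$, shows that the convergence is uniform on $Z$. This contradicts $d(0)=1$. $\Box$

\medskip

The next lemma is a nonlinear version of Lemma \ref{maxp}. No estimate on the Hessian of $v$ is assumed.

\begin{lem}\label{nc}
Let $\tilde v\in\mathcal U$ and $t_0\le-2k-4$. Let $v$ be a solution on $Z$ with $\|v-\tilde v\|\le\epsilon$, and with $|g-\tilde g|\le\kappa$ for $|p|\le1$. If $\epsilon>0$ is small depending on $t_0$, then for $t\le t_0$ and $|p|\le\frac12$,
$$|v-\tilde v|\le M_0+Ce^{ct_0}\epsilon+(\kappa+\epsilon^2)(t_0-t),\qquad M_0:=\sup_{|p|\le1}|v-\tilde v|(t_0,p).$$
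\end{lem}

\pf{Lemma \ref{nc}} By Lemma \ref{pog}, $\tilde v_{pp}\ge8kc_0I$ in $Z$ for some $c_0>0$. Fix $|p_1|\le\frac12$. Let $t_1=t_0+2k+4$, and let $\ell$ be the tangent plane of $\tilde v(t_1,\cdot)$ at $p_1$. We work in $\{t\le t_0,\ |p-p_1|\le\frac12\}$. Set
$$\sigma=t_1-t,\qquad \alpha=8|t_0|\epsilon/c_0\le\tfrac14,\qquad a=\pm\alpha,\qquad \theta=\frac{a\sigma}{1+a},$$
and
$$F_a=(1+a)\tilde v(t+\theta,p)-a\ell(p)+ac_0\sigma|p-p_1|^2.$$

Note that $(1+a)(t+\theta)=t+at_1$. By concavity in $t$, the quotient $\big((1+a)\tilde v(t+\theta,p)-\tilde v(t,p)\big)/a$ is at least $\tilde v(t_1,p)$. It is at most the value of $\tilde u^*-t_1\tilde q$ at time $t$ (if $a>0$) or $t+\theta$ (if $a<0$). With (\ref{ustar}) this gives
\begin{equation}\label{Fa}
\frac{F_a-\tilde v}a\ge c_0\sigma|p-p_1|^2,\qquad \frac{F_a-\tilde v}a(t,p_1)\le Ce^{ct_0}.
\end{equation}
In particular $|F_a-\tilde v|\ge\epsilon(1+|t|)$ when $|p-p_1|=\frac12$.

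With the derivatives of $\tilde v$ taken at $(t+\theta,p)$, we have
$$-\partial_{tt}F_a=\frac{e^{t+\theta}}{1+a}\det\tilde v_{pp},\qquad D_p^2F_a=(1+a)(\tilde v_{pp}+2c_0\theta I),\qquad -\partial_tF_a=\tilde q+ac_0|p-p_1|^2.$$
Since $\sigma\ge2k+4$, the number
$$(k+1)\log(1+a)+k\log\Big(1+\frac\theta{4k}\Big)$$
is at most $\frac78\theta$ if $a=\alpha$. It is at least $\frac78\theta$ if $a=-\alpha$ and $\sigma\le1/\alpha$. Therefore $-\partial_{tt}F_\alpha>e^t\det D_p^2F_\alpha$. For $\sigma\le1/\alpha$, $F_{-\alpha}$ is convex in $p$ and satisfies the opposite strict inequality.

Let $\overline v=F_\alpha+M_0+(\kappa+\epsilon^2)(t_0-t)$. By (\ref{Fa}), $\overline v\ge v$ on $\{t=t_0\}$ and on $\{|p-p_1|=\frac12\}$. The flux of $\overline v$ exceeds $g$, so $\overline v-v\to\infty$ as $t\to-\infty$. The strict inequality rules out an interior minimum of $\overline v-v$. Hence $v\le\overline v$.

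Let $\underline v=F_{-\alpha}-M_0-(\kappa+\epsilon^2)(t_0-t)$. For $\sigma\ge1/\alpha$, Lemma \ref{decay} gives $\tilde q<\tilde g+\epsilon^2$ if $\epsilon$ is small. So $-\underline v_t<g<-v_t$ there, and $v-\underline v$ decreases in $t$. A negative infimum of $v-\underline v$ would thus be attained where $\sigma<1/\alpha$, and this is impossible as before. Hence $v\ge\underline v$.

The lemma follows by evaluating both barriers at $p=p_1$. $\Box$

\begin{lem}\label{improve}
There are $J,C,\epsilon_0>0$ with the following property. Let $\tilde v$ be entire with $[\tilde v-V]\le\epsilon_0$. Let $v$ be a solution on $Z$ with
$$[v-\tilde v]\le\epsilon\le\epsilon_0,\qquad \sup_{|p|\le1}|g-\tilde g|\le\epsilon_0\epsilon.$$
Then $[v_{-J}-\tilde v_{-J,G}]\le\epsilon/2$ for some $G$ with $|G-I|\le C\epsilon$.
\end{lem}

\pf{Lemma \ref{improve}} The constants $J$ and $C$ are found in the course of the proof and depend only on $V$. Suppose that the conclusion fails for $v^i,\tilde v^i,\epsilon_i$ with $\epsilon_0=1/i$. After adding affine functions of $p$, we have $\|\tilde v^i-V\|\to0$ and $\|v^i-\tilde v^i\|\le\epsilon_i$.

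By interior Schauder estimates, a subsequence of $(v^i-\tilde v^i)/\epsilon_i$ converges in the interior of $Z$ to a solution of $Lw=0$. By Lemma \ref{nc} with $t_0=-2k-4$, we have $|w|\le C$ on $\{t\le0,\ |p|\le\frac12\}$, a set that contains $\Theta_{-2}Z$. Lemma \ref{linear} then gives $J>4$ and $\nu=\ell+B[p']-2(\operatorname{tr}B)q$, with $|B|\le C$, such that
$$|(w-\nu)_{2-J}|\le e^{-2}/4\quad\mbox{in }Z.$$

Let $G_i=I+\epsilon_iB$ and $\hat v^i=\tilde v^i_{0,G_i}+\epsilon_i\ell$. Then $(\hat v^i-\tilde v^i)/\epsilon_i\to\nu$ locally uniformly in the interior of $Z$. This quotient is bounded in $\|\cdot\|$, since $|\tilde v^i_p|\le C(1+|t|)$ and $|\tilde v^i_t|\le C$. The convex functions $\tilde g^i$ converge to $g_V$, which does not depend on $p'$. So their Lipschitz constants in $p'$ tend to zero, and the fluxes of $\hat v^i$ and $v^i$ differ by $o(\epsilon_i)$ for $|p|\le\frac12$.

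Apply Lemma \ref{nc} to $v^i_{2-J}$ and $\hat v^i_{2-J}$, whose distance in $\|\cdot\|$ is at most $C(J)\epsilon_i$. Choose $t_0$ so negative that the middle term of the estimate is at most $e^{-2}\epsilon_i/8$. For $t_0\le t\le0$ use the locally uniform convergence. We get
$$|(v^i-\hat v^i)_{2-J}|\le\big(\tfrac38e^{-2}+o(1)(1+|t|)\big)\epsilon_i\qquad\mbox{for }t\le0,\ |p|\le\tfrac12.$$
Hence $\|(v^i-\hat v^i)_{-J}\|\le\epsilon_i/2$ for large $i$, a contradiction. $\Box$

\medskip

\pf{Proposition \ref{stab}} Put $N_j=N-jJ$ and $G_0=I$. We construct $G_j$ inductively as long as $N_j\ge s_0$. Let
$$d_j=[v_{N_j}-\tilde v_{N_j,G_j}],\qquad \kappa_j=\big(\Omega+\epsilon_1e^{s_0/2}|G_j-I|\big)e^{-N_j/2}.$$
The fluxes of these two solutions differ by at most $\kappa_j$ for $|p|\le1$. For $G$ close to $I$ we have $[\tilde v_{s,G}-\tilde v_s]\le C|G-I|$. So as long as $d_j$, $\kappa_j$ and $|G_j-I|$ are small, Lemma \ref{improve} applies with $\epsilon=d_j+\kappa_j/\epsilon_0$. It gives $G_{j+1}$ with
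$$d_{j+1}\le\tfrac12(d_j+\kappa_j/\epsilon_0),\qquad |G_{j+1}-G_j|\le C(d_j+\kappa_j).$$
Summing these inequalities,
$$\max_{i\le j+1}|G_i-I|+\sum_{i\le j+1}d_i\le C\Big(E+\epsilon_1\max_{i\le j}|G_i-I|\Big).$$
If $\epsilon_1$ is small, the left side is at most $CE$, and the induction continues. At the last step $N_j<s_0+J$ and $[v_{N_j}-\tilde v_{N_j}]\le CE$. This implies the assertion. $\Box$

\section{Proof of Theorem \ref{thm2}}

\noindent{\bf Asymptotic behavior.} Let $v$ be an entire solution with flux $g$. Take $K$ from Lemma \ref{K}, and $s_i,G_i$ from Proposition \ref{blow}. We apply Proposition \ref{stab} to $v_{0,G_i}$ and $\tilde v=V$, with $N=s_i$. By (\ref{flux}) we can take $\Omega_i=C(|G_i|+1)$.

We claim that the $G_i$ are bounded. Suppose $|G_i|\to\infty$. Define $r_i\to\infty$ by $\Omega_ie^{-r_i/2}=\eta$, where $\eta$ is a small constant. For large $i$ we have $r_i\le s_i$, so $[v_{r_i,G_i}-V]\le C\eta$. Hence the Hessian of $v_{r_i,G_i}$ at $(-1,0)$ is close to that of $V$. This means that at some time $T_i$,
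$$\lambda(T_i,0)\approx e^{r_i},\qquad H_{T_i}[G_ip']\approx e^{r_i}|p'|^2.$$
Thus $T_i\to\infty$, while $H_{T_i}[e]\le Ce^{r_i}|G_i|^{-2}\le C\eta^{-2}$ for some unit vector $e\in K'$. This contradicts Lemma \ref{K}.

The inverses $G_i^{-1}$ are bounded as well. Indeed $G_i^Tv_{p'p'}(T,0)G_i\to I$ along a sequence $T\to\infty$, and $v_{pp}(T,0)\le C$ by Lemma \ref{pog}. So a subsequence of $G_i$ converges to an invertible $G$. Applying Proposition \ref{stab} with a fixed large $s_0=s$ and letting $i\to\infty$, we obtain
\begin{equation}\label{asym}
[v_{s,G}-V]\le Ce^{-s/2}\qquad\mbox{for all large }s.
\end{equation}
The convergence is smooth in the interior of $Z$. Therefore, as $t\to\infty$ with $p$ fixed, $v_{p'p'}\to(GG^T)^{-1}$ and the other blocks of $v_{pp}$ tend to zero. So (\ref{defA}) holds with $A[p]=|G^{-1}p'|^2$. Since $\ker A=K$, we have $A\in\mathcal A_\Delta$. This proves (i).

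\medskip

From now on $A\in\mathcal A_\Delta$ is given, $K=\ker A$, and the coordinates are chosen so that $A[p]=|p'|^2$. The model $V$ is determined by these data.

\medskip

\noindent{\bf Uniqueness.} Let $v$ and $\tilde v$ have the same $g$ and $A$. For both of them the matrix $G$ in (\ref{asym}) is orthogonal, so $[v_s-V]\to0$ and $[\tilde v_s-V]\to0$. Since $g$ is Lipschitz, Proposition \ref{stab} applies with $\Omega=0$ for every large $s_0$. Letting $N\to\infty$ gives $[v_{s_0}-\tilde v_{s_0}]=0$. Hence $v-\tilde v$ is an affine function of $p$. This says that $u$ and $\tilde u$ differ by a translation in $y$ and a constant.

\medskip

\noindent{\bf Existence.} We first construct solutions $v^N$ on $\Theta_NZ$ with flux $g$ and $[v^N_N-V]\to0$.

Let $\epsilon_N=\sup_{|p|\le2}|g_N-g_V|$, which tends to zero by (\ref{flux}). Let $\hat g=\max(g_N+\epsilon_N,g_V)$. This is a convex function, it equals $g_N+\epsilon_N$ for $|p|\le2$, and $P_{\hat g}\subset P_{g_V}$.

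On $\{t\le1,\ |p|\le R\}$ the function $V-|t|g_V$ is bounded. So by convexity $|V_p|\le C|t|+C_R$ there, with $C$ independent of $R$. Choose a large $\Lambda$ and a smooth $\chi>0$ on $\R^n$ with
$$\int e^t\chi\,dx<\infty,\qquad \chi=1\ \mbox{ on }\{t\le1,\ |y|\le\Lambda(1+|t|)\}.$$
Then $Du_V$ pushes $e^t\chi\,dx$ forward to $\vartheta\,dz$, where $\vartheta=\chi\circ Du_V^*$. The function $\log\vartheta$ is bounded on bounded subsets of $P_{g_V}$, and $\vartheta=1$ on the image of $\{t\le1,\ |p|\le2\}$.

Let $\hat u$ be the convex function whose gradient pushes $c_Ne^t\chi\,dx$ forward to the restriction of $\vartheta\,dz$ to $P_{\hat g}$. Here $c_N\to1$ equalizes the masses. By (A3), $\hat u$ is smooth, its gradient image is $P_{\hat g}$, and $\hat u\to u_V$ locally uniformly after adding constants. So its partial Legendre transform $\hat v$ has flux $\hat g$, and $\hat v\to V$ and $\hat v_t\to V_t$ locally uniformly.

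For $t\le t_0$ we have $\hat g\le-\hat v_t\le-\hat v_t(t_0,\cdot)$. Letting $t_0\to-\infty$, we see that $\hat v_t\to V_t$ uniformly on $\{t\le1,\ |p|\le2\}$. It follows that on $\{t\le\frac12,\ |p|\le1\}$, for large $N$,
$$|\hat v_p|\le\Lambda(1+|t|),\qquad -\hat v_t\le-V_t(1,p).$$
Thus $\chi=1$ and $\vartheta(D\hat u)=1$ there, that is, $\det D^2\hat u=c_Ne^t$. We define $v^N$ by
$$v^N_N(t,p)=\hat v(t-\log c_N,p)+\epsilon_Nt.$$
It has the required properties.

Proposition \ref{stab} with $\tilde v=V$ now gives $[v^N_s-V]\le C\big([v^N_N-V]+e^{-s/2}\big)$ for all $s\le N$ larger than a constant. After adding affine functions of $p$, a subsequence of $v^N$ converges locally uniformly on $\R\times\R^k$. The limit $v$ is convex in $p$ and concave in $t$, and it satisfies (\ref{asym}) with $G=I$.

We check that the flux of $v$ is $g$. It is at least $g$, because $-v^N_t\ge g$. For the other inequality fix $p_1$ and $\eta>0$. On $\{t\le0,\ |p-p_1|\le1\}$ we have $v^N\le C_1(1+|t|)$ uniformly in $N$. Let
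$$\overline v=C_1+|t|\big(g(p_1)+\eta+\Gamma|p-p_1|^2\big)+C_1|p-p_1|^2+\beta(t).$$
Here $\Gamma$ is so large that the coefficient of $|t|$ exceeds $g$, and exceeds $C_1$ when $|p-p_1|=1$. The function $\beta\ge0$ is bounded and satisfies $-\beta''>e^t(2\Gamma|t|+2C_1)^k$. Then $\overline v$ is a strict supersolution, and $v^N\le\overline v$ as in Lemma \ref{nc}. So the flux of $v$ at $p_1$ is at most $g(p_1)+\eta$.

Finally let $u(t,y)=\sup_p(y\cdot p-v(t,p))$. We show that the convex set $O=\{u<\infty\}$ is $\R^n$. Write $v_s=V+\ell_s(p)+O(e^{-s/2})$ in the norm $\|\cdot\|$. Comparing consecutive integer scales, we see that $D_{p'}\ell_s\to0$ and that $D_{p''}\ell_s$ is bounded. Hence for large $s$
$$O\supset\{ms\}\times\{|y'|\le ce^{s/2}\}\times\{y''_s\},\qquad\mbox{with }y''_s\mbox{ bounded}.$$
So the recession cone of $\overline O$ contains $(1,0,0)$ and all vectors $(0,y',0)$. For $\sigma\in\Delta$ and $\tau>0$,
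$$v(t-\tau,p)\ge v(t,p)+\tau g(p)\ge v(t,p)+\tau(\sigma\cdot p-C).$$
So the recession cone also contains $(-1,\sigma)$. Since $0$ is an interior point of $\Delta''$, the recession cone is $\R^n$, and $O=\R^n$.

Thus $v$ is superlinear in $p$. The partial Legendre transforms of the $v^N$ therefore converge to $u$ locally uniformly, and they solve (\ref{eq}) on any given compact set once $N$ is large. So $u$ is an entire solution with flux $g$, and (\ref{asym}) gives (\ref{defA}). This completes the proof of Theorem \ref{thm2}. $\Box$

\section{Proof of Theorem \ref{thm3}}

Let $P=P_g$ be a Delzant polyhedron and let $u$ be an entire solution with gradient image $P$. The measure $e^tdx$ corresponds to the Calabi-Yau volume form $dV$ of $X$. On invariant functions, $L$ is the Laplacian of the K\"ahler metric.

Since $P$ has a vertex, $\Delta$ has an interior point $\sigma$. The function $\psi(z)=q-\sigma\cdot p+C$ is at least $1$ and proper on $\overline P$, for a suitable $C$. Let $u_0$ be the Guillemin potential \cite{gui} of $P$. It defines a smooth K\"ahler metric on $X$, and $\psi(Du_0)$ is proper on $X$. Both $u^*$ and $u_0^*$ are superlinear, and bounded on bounded subsets of $P$.

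\medskip

\noindent{\bf Comparison of moment maps.} Let $w_1,w_2$ be convex, with gradients in $\overline P$. Suppose that $w_1^*$ and $w_2^*$ are bounded on $P\cap\{\psi\le H+1\}$, and that $w_2^*$ is bounded below by a superlinear function. Then
\begin{equation}\label{proper}
\{\psi(Dw_1)\le H\}\subset\{\psi(Dw_2)\le R\},
\end{equation}
where $R$ depends only on $H$ and these bounds. To see this, let $z_i=Dw_i(x)$ with $\psi(z_1)\le H$, and suppose that $\theta^{-1}:=\psi(z_2)-\psi(z_1)\ge1$. Then
$$\theta\big(w_2^*(z_2)-w_2^*(z_1)\big)\le\theta\,x\cdot(z_2-z_1)\le w_1^*\big(z_1+\theta(z_2-z_1)\big)-w_1^*(z_1)\le C.$$
So $w_2^*(z_2)\le C\psi(z_2)$, which bounds $z_2$.

\medskip

\noindent{\bf Approximation.} Fix a large $H$. Cut $\overline P$ by a distant rational half space and resolve the new singular faces. This gives a compact Delzant polytope $P'\subset\overline P$ that agrees with $\overline P$ on $\{\psi\le R_1\}$, with $R_1$ as large as we wish. Its toric manifold $X'$ is compact and contains $X$. Let $\omega'$ be a smooth invariant K\"ahler form on $X'$ with moment polytope $P'$.

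The function $u'(x)=\sup_{z\in P'}(x\cdot z-u^*(z))$ is a bounded potential in the class of $\omega'$. It equals $u$ on $Q=\{Du\in P'\}$, and its Monge-Amp\`ere measure is $1_Q\,dV$. By (\ref{proper}), $Q$ is relatively compact in $X$. Also by (\ref{proper}), $\overline Q$ contains a neighborhood of any given compact set $X_1\subset X$ when $R_1$ is large.

Approximate $1_Q\,dV$ in $L^2$ by smooth positive invariant volume forms of the same mass that equal $dV$ near $X_1$. Yau's theorem \cite{yau} gives smooth invariant K\"ahler metrics $\omega_j$ on $X'$ with these volume forms. By Ko{\l}odziej's stability theorem \cite{kol}, their potentials $u_j$ can be normalized to converge uniformly to $u'$. So $|u_j^*-u^*|\le1$ on $P'$ for large $j$.

Let $\psi_j=\psi(Du_j)$, a smooth function on $X'$. By (\ref{proper}) we can choose $X_1$, independently of $R_1$, so that $\{\psi_j\le H\}\subset X_1$. On this set $\omega_j$ is Ricci-flat and $L\psi_j=1$. Again by (\ref{proper}), the sets $\{\psi_j\le H/4\}$ contain any given compact subset of $X$ when $H$ is large.

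\medskip

\noindent{\bf Estimates.} The function $M=|\nabla\psi_j|^2$ satisfies (\ref{kato}) with $\xi=(1,-\sigma)$. By continuity this holds on the divisors too, wherever $M>0$. Let $\eta=H-\psi_j$. At the maximum point of $\log M+4k\log\eta$ we get
$$0\ge\frac{4kM}{\eta^2}-\frac{4k}\eta-\frac1{kM},$$
so $M\le2\eta$ there. Hence
\begin{equation}\label{grad}
|\nabla\psi_j|^2\le C(n)H\qquad\mbox{on }\{\psi_j\le H/2\}.
\end{equation}

Write $\omega_j=\omega'+i\partial\bar\partial\phi_j$, where the $\phi_j$ are uniformly bounded. The Chern-Lu inequality gives $L\log\operatorname{tr}_{\omega_j}\omega'\ge-B\operatorname{tr}_{\omega_j}\omega'$, with $B$ depending only on $\omega'$. So $F=e^{-(B+1)\phi_j}\operatorname{tr}_{\omega_j}\omega'$ satisfies $L\log F\ge cF-C$. At the maximum point of $\log F+2\log(H/2-\psi_j)$, estimate (\ref{grad}) gives $(H/2-\psi_j)^2F\le C$.

Thus $\omega_j\ge c\,\omega'$ on $\{\psi_j\le H/4\}$. Since the volume form is fixed there, also $\omega_j\le C\omega'$. The complex Evans-Krylov estimate \cite{wang} and Schauder estimates bound all derivatives of $\omega_j$ on smaller sets. So $i\partial\bar\partial u$ extends to a smooth Ricci-flat K\"ahler metric on $X$. By (\ref{grad}) and (\ref{proper}), $\psi(Du)^{1/2}$ is a proper Lipschitz function for this metric. Hence the metric is complete.

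\medskip

\noindent{\bf The converse.} Consider a complete invariant Ricci-flat K\"ahler metric on $X$. Since $X$ is simply connected, the torus action is Hamiltonian. On $(\mathbb C^*)^n$ the metric is $i\partial\bar\partial u$ for a convex function $u$ on $\R^n$, and $Du$ is the moment map. This map sends the $i$-th toric divisor into a hyperplane $\{q=\sigma_i\cdot p+c_i\}$, and it sends the open orbit above all these hyperplanes.

The function $\log\det D^2u$ is pluriharmonic, hence affine. Smoothness across the divisors forces its derivative along each $(1,-\sigma_i)$ to be $1$, so it equals $t$ plus a constant. After a translation in $t$, $u$ solves (\ref{eq}). By Theorem \ref{thm1} its gradient image is $P_g$ for some $g\ge\max_i(\sigma_i\cdot p+c_i)$.

Fix $p$. The curve $t\mapsto(t,p)$, $t\le0$, has length $\int_{-\infty}^0\lambda^{1/2}dt$, which is finite by Lemmas \ref{decay} and \ref{local}. By completeness it converges to a point of $X$, and this point lies on a divisor. Therefore $g(p)=\sigma_i\cdot p+c_i$ for some $i$. So $g=\max_i(\sigma_i\cdot p+c_i)$, and $u$ is one of the solutions in Theorem \ref{thm2}. $\Box$

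\medskip

Corollary \ref{cor1} is the case $g=\max(0,-p_1,\dots,-p_k)$. The flat metric has the potential $u=e^{y_1}+\dots+e^{y_k}+e^{t-y_1-\dots-y_k}$. Along $p=0$ we have $u_{yy}\approx e^{t/n}I$, so $A=0$.

\section{Appendix: Results quoted in the proofs}

\noindent{\bf (A1)} (Alexandrov; see \cite{fig}.) Let $S\subset\R^n$ be bounded, open and convex. Let $w$ be convex with $w=0$ on $\partial S$, and let $\mu$ be its Monge-Amp\`ere measure. Then
$$c\,\mu(\tfrac12S)|S|\le|\min w|^n\le C\mu(S)|S|,$$
where $\frac12S$ is the dilate of $S$ about its centroid. If $S$ lies between concentric balls of radii $1$ and $n$, then $|w(x)|^n\le C\mu(S)\operatorname{dist}(x,\partial S)$.

\medskip

\noindent{\bf (A2)} (Pogorelov, Caffarelli \cite{c1,c2}; see \cite{fig}.) Let $\det D^2w=f$ with $f$ smooth and positive. The contact set of $w$ with a supporting plane is either a point or has no extremal point in the domain. In particular an entire solution is strictly convex. Suppose that $w=0$ on $\partial S$, where $S$ lies between concentric balls of radii $1$ and $n$. Then on compact subsets of $S$, the matrices $(D^2w)^{\pm1}$ and all derivatives of $w$ are bounded in terms of the distance to $\partial S$ and the norms of $\log f$. Consequently, solutions that converge locally uniformly to a strictly convex solution converge smoothly.

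\medskip

\noindent{\bf (A3)} (McCann \cite{mc}, Caffarelli \cite{c3}, Cordero-Erausquin and Figalli \cite{cf}.) Let $F$ be a smooth positive density on $\R^n$. Let $G$ be a smooth positive density of the same finite mass on an open convex set $P$, with $\log G$ bounded on bounded subsets of $P$. There is a convex function $w$, unique up to a constant, such that $Dw$ pushes $F\,dx$ forward to $G\,dz$. It is smooth, and $Dw$ is a diffeomorphism of $\R^n$ onto $P$. Weak limits of cyclically monotone couplings are cyclically monotone, and such a coupling is unique. So if $F$ is fixed up to a factor and the target measures converge weakly, with their masses, then the potentials converge locally uniformly modulo constants.

\medskip

\noindent{\bf (A4)} (Berman-Berndtsson \cite{bb}, extending Wang-Zhu \cite{wz}.) Let $Q\subset\R^l$ be a convex body with barycenter $0$. There is a smooth convex function $\phi$ on $\R^l$ with $\det D^2\phi=e^{-\phi}$ and $D\phi(\R^l)=\operatorname{int}Q$. It is unique up to translation.

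\medskip

\noindent{\bf (A5)} (Brascamp-Lieb \cite{bl}; see \cite{ce} for the equality case.) Let $\gamma=e^{-W}dx$ be a probability measure, with $W$ smooth and $D^2W>0$. For smooth $f\in L^2(\gamma)$,
$$\operatorname{Var}_\gamma f\le\int W^{ij}f_if_j\,d\gamma.$$
Equality holds only if $f$ is an affine function of $DW$.

\end{document}
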